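# A Subspace Theorem for values of E-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Schmidt–Schlickewei Subspace Theorem to linear forms whose coefficients are values of E-functions, up to a very thin set of exceptional heights. For E-functions over $\mathbb Q$ and the real place alone, there are no large exceptional heights. We deduce that the expansion of $e$, or of any irrational real E-value, in an integer base is not automatic, and that E-values and values of Mahler functions are linearly disjoint over $\overline{\mathbb Q}$. The same method shows that all transcendental E-values are S-numbers, and that all irrational real E-values have irrationality exponent at most $9/2$.

## 1. Introduction

An *E-function* is a series $\sum a_kz^k/k!\in\overline{\mathbb Q}[[z]]$ that satisfies a linear differential equation over $\overline{\mathbb Q}(z)$, and for which the conjugates of $a_k$ and the common denominator of $a_0,\dots,a_k$ grow at most exponentially.

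For a number field $K\subset\mathbb C$, let $\mathbf E_K$ be the ring of values $f(1)$ of E-functions $f\in K[[z]]$. It contains $f(\alpha)$ for all $\alpha\in K$. Put $\mathbf E=\bigcup_K\mathbf E_K$, and let $\mathbf F$ be its field of fractions. For algebraic $\alpha$, the field $\mathbf F$ contains $\alpha$, $e^\alpha$, $\tan\alpha$ and $J_0(\alpha)$.

### Known results

Beukers [Be], building on André [An], determined when a linear form in E-values vanishes. The quantitative problem, which goes back to Siegel and Lang, is how small such a form can be. The best previous results are, to my knowledge, the following.

* **Over $\mathbb Q$.** Shidlovskii [Sh] proved the optimal measure for the values of all coordinates of a linearly independent solution of a differential system. Chudnovsky [Ch] announced an optimal measure for arbitrary families, but his zero estimate has a gap (see [FR2]). Zudilin [Zu] filled it under extra hypotheses. Fischler and Rivoal [FR2] proved that irrational elements of $\mathbf E_{\mathbb Q}$ have irrationality exponent 2.
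* **Over a field of degree $d$.** Fischler and Rivoal [FR1] bounded the irrationality exponent by $d(m+1)^d$, where $m$ is the order of the differential equation. For $e^\alpha$, Kappe [Ka] obtained $4d^2-2d$. The conjectured value is 2 [FR1, Conjecture 1].
* **Mahler's classification.** E-values are not U-numbers [FR1, AF1, AF2]. The transcendental ones are conjectured to be S-numbers [FR1, AF1].
* **Digits.** For $e$, the number $p(n)$ of distinct blocks of $n$ digits satisfies $p(n)-n\to\infty$ [Ad], and even $\liminf p(n)/n>1$ [BK]. Such bounds do not exclude that a finite automaton generates the digits.

### New results

Call $\mathcal Q\subset[3,\infty)$ **thin** if there is a $C$ such that, for every $X\ge1$, the set $\{\log\log Q:Q\in\mathcal Q\}\cap[X,2X]$ can be covered by $C$ intervals of length 1. A thin set meets only $O(\log N)$ of the intervals $[2^{2^k},2^{2^{k+1}}]$ with $k\le N$. Thinness is preserved by finite unions and by $Q\mapsto Q^c$.

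Let $S\ni\infty$ be a finite set of places of $\mathbb Q$, and $\mathbb Z_S$ the ring of $S$-integers. Fix an extension of each $|\cdot|_p$ to $\overline{\mathbb Q}$. Vectors carry the maximum norm.

**Theorem 1.** *For $v\in S$, let $L_{v,1},\dots,L_{v,r}$ be independent linear forms in $r$ variables, with coefficients in $\mathbf F$ if $v=\infty$ and in $\overline{\mathbb Q}$ otherwise. Let $\varepsilon>0$. There is a finite union $\mathcal Z$ of proper subspaces of $\mathbb Q^r$ such that the set of $Q\ge3$ for which*
$$\max_{v\in S}|x|_v\le Q,\qquad \prod_{v\in S}\prod_{i=1}^r|L_{v,i}(x)|_v\le Q^{-\varepsilon}\tag{1}$$
*has a solution $x\in\mathbb Z_S^r\setminus\mathcal Z$ is*

*(a) thin;*

*(b) bounded, if $S=\{\infty\}$ and the coefficients lie in $\mathbf E_{\mathbb Q}$.*

Part (b) gives an optimal measure of the kind announced by Chudnovsky.

**Corollary 2.** *Let $\xi_1,\dots,\xi_r\in\mathbf E_{\mathbb Q}$ be linearly independent over $\mathbb Q$, and let $\varepsilon>0$. For all but finitely many $x\in\mathbb Z^r$,*
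$$|x_1\xi_1+\dots+x_r\xi_r|>|x|^{1-\varepsilon}\prod_i\max(1,|x_i|)^{-1}\ge|x|^{1-r-\varepsilon}.$$

**Theorem 3.** *Let $\varepsilon>0$.*

*(a) Every irrational real $\xi\in\mathbf F$ has irrationality exponent at most $9/2$. Moreover, only $O(\log\log\log N)$ reduced fractions with $q\le N$ satisfy $|\xi-p/q|<q^{-2-\varepsilon}$.*

*(b) Let $\xi$ be a quotient of elements of $\mathbf E_K$, and $d=[K:\mathbb Q]$. Then $|\xi-y|>H(y)^{-2dk-\varepsilon}$ for all but finitely many algebraic $y$ of degree $k$, where $H$ is the naive height. Hence every transcendental element of $\mathbf F$ is an S-number.*

**Theorem 4.** *Let $\xi\in\mathbf F$ be real and irrational, and let $p(n)$ count the distinct blocks of length $n$ in its expansion in an integer base $b\ge2$. For every $C$, the set $\{b^n:n\ge2,\ p(n)\le Cn\}$ is thin. In particular $\limsup p(n)/n=\infty$, and no finite automaton generates the expansion.*

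A *Mahler function* is a series $f\in\overline{\mathbb Q}[[z]]$ such that $f(z),f(z^q),f(z^{q^2}),\dots$ are linearly dependent over $\overline{\mathbb Q}(z)$ for some integer $q\ge2$. Let $\mathbf M$ be the $\overline{\mathbb Q}$-algebra generated by the values of all Mahler functions at algebraic points $0<|\alpha|<1$ that are not poles. Adamczewski and Faverjon [AF3] proved a linear disjointness theorem inside $\mathbf M$. We determine the relations between $\mathbf M$ and $\mathbf E$.

**Theorem 5.** *$\mathbf F$ and $\mathbf M$ are linearly disjoint over $\overline{\mathbb Q}$. In particular $\mathbf E\cap\mathbf M=\overline{\mathbb Q}$, and $e$ and $\sum 2^{-2^k}$ are algebraically independent.*

I have not been able to remove the thin set from Theorem 1(a). Thus the conjectured irrationality exponent 2 remains open for general elements of $\mathbf E$. No effectivity is claimed.

### Method

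Rescale $z$ by a suitable algebraic number of size about $n$. The Taylor polynomial of degree $n$ of an E-function then has logarithmic height $O(n)$. This is negligible compared with the logarithmic precision $n\log n$ to which it gives $f(1)$, so it can serve as an algebraic target in Roth's method. The point $z=1$ acquires height about $\log n$. We use this to prove a zero estimate (§3) that replaces both Roth's lemma and Shidlovskii's lemma.

Several ideas are borrowed. The variables $T$ below adapt Chudnovsky's graded Padé approximations [Ch]. The passage through hyperplanes and exterior powers is Schmidt's [Sc]. The use of filtrations with the law of large numbers follows Faltings and Wüstholz [FW]. Section 7 follows [AB], and §8 is inspired by [CZ].

## 2. Preparations

We write $h$ for the absolute logarithmic Weil height. We use two results on E-functions.

**(A)** [An, Théorèmes 4.2, 4.3] Every E-function is annihilated by an operator in $\overline{\mathbb Q}[z,d/dz]$ whose leading coefficient is a power of $z$. If the function is in $\mathbb Q[[z]]$, taking a trace gives such an operator over $\mathbb Q$.

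**(L)** [FR1, Theorem 1] Given $\xi_1,\dots,\xi_r\in\mathbf E$, there is a $C$ such that every nonzero sum $\sum y_i\xi_i$ with $y\in\mathbb Z^r$ has modulus $\gg|y|^{-C}$.

**Lemma 6.** *Let $\Xi$ be a matrix over $\mathbf E_K$. There exist integers $\kappa,q_0\ge1$, convergent series $t_1,\dots,t_s\in(z-1)\mathbb Q[[z-1]]$, and a convergent series $\theta\in\mathbb Q[[z-1,T_1,\dots,T_s]]$ integral over $\mathbb Z[z,T]$, with the following properties, where $B=\mathbb Z[z,T,\theta]$.*

1. *The $t_i$ are algebraically independent over $\mathbb C(z)$. They are among the coordinates of a solution of a linear differential system over $\mathbb Q[z,1/z]$.*
2. *$q_0^kt_i^{(k)}(1)\in\mathbb Z$ for all $k$, and $\theta(1+q_0z,q_0T)\in\mathbb Z[[z,T]]$.*
3. *$\mathbb Q(z)$ is algebraically closed in the fraction field of $B$.*
4. *There are finitely many $b_0,b_1,\ldots\in B$, and matrices $G_i(z)$ whose entries are E-functions over $K$ evaluated at $z^\kappa$, such that*
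$$\sum_{i\ge1}b_i(z,t(z))\,G_i(z)=b_0(z,t(z))\,\Xi,\qquad b_0(z,t(z))\not\equiv0.$$

*Proof.* Expand Taylor coefficients in a basis of $K/\mathbb Q$. The entries of $\Xi$ become $K$-linear combinations of values at 1 of E-functions over $\mathbb Q$. By (A), these functions are among the coordinates of a vector $F$ of E-functions over $\mathbb Q$ solving a system over $\mathbb Q[z,1/z]$.

Let $U$ be the fundamental matrix with $U(1)=I$, and let $\varphi=(\varphi_i)$ list the entries of $U^{-1}$. They lie in $\mathbb Q[[z-1]]$ and also solve a system over $\mathbb Q[z,1/z]$. Since $U^{-1}F=F(1)$, we have $\Xi=\sum\varphi_i(z)G_i(z)$ with matrices $G_i$ of E-functions over $K$.

The algebraic closure of $\mathbb C(z)$ in $\mathbb C(z,\varphi)$ is a finite extension. Its elements continue meromorphically along all paths in $\mathbb C^*$, so it equals $\mathbb C(z^{1/\kappa})$ for some $\kappa$. Replace $z$ by $z^\kappa$ in $\varphi$ and the $G_i$. Then $\mathbb C(z)$ is algebraically closed in $\mathbb C(z,\varphi)$.

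Let $Z$ be the Zariski closure, over $z\ne0$, of the germ $(z,\varphi(z))$. It is irreducible and defined over $\mathbb Q$. The local flow of the differential system preserves $Z$, hence its singular locus. The germ is a Zariski dense trajectory, so $(1,\varphi(1))$ is a smooth point. Also $dz\neq0$ on its tangent space.

Thus $z-1$ and some of the coordinates $T_i=\varphi_i-\varphi_i(1)$ form local parameters on $Z$. Let $t_i(z)$ be their restrictions to the germ. This gives property 1.

Every coordinate function on $Z$ is an algebraic power series in $\mathbb Q[[z-1,T]]$. Take an integer combination of them that generates $\mathbb Q(Z)$ over $\mathbb Q(z,T)$, and multiply it by a polynomial to get an integral element $\theta$. Choose $b_0\in\mathbb Z[z,T]\setminus\{0\}$ with $b_i=b_0\varphi_i\in B$ for all $i$. Properties 3 and 4 follow. Property 2 follows from the differential system and Eisenstein's theorem. ∎

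### Scales

Fix $m\ge1$. We work along a sequence of integer tuples $n_1<\dots<n_m$ with $n_1\to\infty$. **All asymptotic notation in §§3–5 refers to this sequence**, and implied constants may depend on all fixed data. We allow two cases.

* **Clustered:** $n_{j+1}/n_j\to\infty$ and $\log n_m\sim\log n_1$. Here $z_1=\dots=z_m$ is a single variable, and $N_j=n_m$.
* **Scattered:** $\log n_{j+1}/(n_j\log n_j)\to\infty$. Here $z_1,\dots,z_m$ are independent variables, and $N_j=n_j$.

Let $m'\in\{1,m\}$ be the number of distinct variables $z_j$. Put
$$\rho_j=\prod_{p\le N_j}p^{1/(\kappa(p-1))},\qquad w_j=\log\rho_j,\qquad \ell_j=n_jw_j,\qquad Q_j=e^{\ell_j}.$$
Then $h(\rho_j)=w_j$, and $w_j\sim\kappa^{-1}\log n_j$ by Mertens' theorem.

## 3. The zero estimate

For each $j$, take variables $T_j=(T_{j,1},\dots,T_{j,s})$ and $Y_j$. Take also an algebraic number $y_j$, varying along the sequence, with $h(y_j)\gg\ell_j$. Give $z_j$ the weight $w_j$, and give $T_{j,i}$ and $Y_j$ the weight $\ell_j$. For nonzero $P\in\overline{\mathbb Q}[z,T,Y]$ define three quantities.

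* $\deg^*P=\sum_x\operatorname{weight}(x)\deg_xP$, summed over the distinct variables.
* $h^*(P)$ is the projective height of $P(\rho z,T,Y)$, where $z_j$ is replaced by $\rho_jz_j$. It is computed with Gauss norms at finite places and Mahler measures at infinite places.
* $\nu(P)$ is the least weight of a term in the power series obtained by substituting
$$T_{j,i}=t_i(z_j)+u_{j,i},\qquad Y_j=y_j+u_{j,0},$$
where $z_j-1$ has weight $w_j$ and each $u_{j,i}$ has weight $\ell_j$.

All three are nonnegative and additive on products. The height $h^*(P)$ differs from the projective height of the coefficient vector of $P(\rho z,T,Y)$ by $O(\sum_x\deg_xP)=o(\deg^*P)$; see [BG, §1.6]. Note that
$$h^*(z_j-1)=w_j,\qquad h^*(Y_j-y_j)=h(y_j).\tag{2}$$

**Proposition 7.** *If $H>0$ and $P\neq0$ vary along the sequence, with $\deg^*P=O(H)$ and $h^*(P)=o(H)$, then $\nu(P)=o(H)$.*

*Proof.* Call polynomials $P$, given along a subsequence, *bad* if $\nu=\nu(P)$ satisfies
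$$\nu>0,\qquad\deg^*P=O(\nu),\qquad h^*(P)=o(\nu).$$
It suffices to show that there are none. Suppose otherwise, and choose bad polynomials involving a fixed set of variables that is as small as possible.

For some positive $\eta\to0$ we have $\deg^*P+h^*(P)/\eta\le C\nu(P)$. By additivity, an irreducible factor satisfies the same inequality. So we may assume that $P$ is irreducible.

Let $x$ be a variable of $P$ of largest weight $\lambda$, and let $D=\deg_xP$. Then $D\lambda=O(\nu)$.

**Step 1. Eventually, $\nu(\partial P/\partial x')<\nu/2$ for every variable $x'$ of $P$.**

Suppose that $P'=\partial P/\partial x'$ has $\nu(P')\ge\nu/2$ along a subsequence. Since $P$ is irreducible, $R=\operatorname{Res}_x(P,P')$ is nonzero. It is a Sylvester determinant of size between $D$ and $2D$, homogeneous in the coefficients of $P$. Hence
$$\deg^*R=O(D\nu),\qquad h^*(R)\le2D\Big(h^*(P)+O\big(\textstyle\sum_{x''}\deg_{x''}P\big)\Big)=o(D\nu).$$

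Resultants are invariant under translation. We can therefore compute $R$ in the local variable $\tilde x$ corresponding to $x$, namely $u_{j,i}$ or $z_j-1$. In the latter case, maximality of $\lambda$ ensures that $P$ contains no $T$-variable attached to $z_j$.

The coefficient of $\tilde x^k$ in $P$ or $P'$ has order at least $\max(0,\nu/2-k\lambda)$. So does every entry in the column of the Sylvester matrix indexed by $\tilde x^k$. Thus
$$\nu(R)\ge\sum_{0\le k<D}\max(0,\nu/2-k\lambda)\ge\frac\nu4\min\Big(D,\frac{\nu}{4\lambda}\Big)\gg D\nu.$$
So $R$ is bad and has fewer variables, a contradiction.

**Step 2. Reduction to one index and bounded degree.**

Say $x$ is one of $z_j,T_{j,i},Y_j$. Every variable of $P$ other than $z_j,T_j,Y_j$ has weight $o(\lambda)=o(\nu)$.

Differentiating in a $T$- or $Y$-variable lowers $\nu$ by at most its weight. By Step 1, no such variable with index other than $j$ occurs. Differentiating in a variable $z_i\ne z_j$ then lowers $\nu$ by at most $w_i$, so these do not occur either. Hence $P\in\overline{\mathbb Q}[z_j,T_j,Y_j]$, and we drop the index $j$.

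If $x=z$, then $P$ is a constant multiple of $z-1$, which is not bad by (2). So $\lambda=\ell$. Step 1 with $x'=x$ gives $\nu<2\ell$. Thus $\nu\asymp\ell$, the degree of $P$ in $T,Y$ is bounded, $\deg_zP=O(n)$, and $h^*(P)=o(\ell)$.

**Step 3. Use of the differential equation.**

Put $f(z)=P(z,t(z),y)$. If $f=0$, Lemma 6(1) shows that $P$ is a constant multiple of $Y-y$, which is not bad by (2). So $f\ne0$, and $\operatorname{ord}_1f\ge\nu/w\gg n$.

The functions $t(z)^\gamma y^k$ of bounded degree are among the coordinates of a solution $g$ of a fixed system $g'=\Omega g$ over $\mathbb Q[z,1/z]$. The system does not depend on $y$. Write $f=p_0g$, where the row $p_0$ lists the coefficients of $P$ in $\overline{\mathbb Q}[z]$, padded with zeros.

Put $p_{i+1}=p_i'+p_i\Omega$. Let $U$ be a fundamental matrix, holomorphic and invertible at 1. Then $p_iU=(p_0U)^{(i)}$.

The entries of $p_0U$ span a complex vector space containing $f$, of some bounded dimension $k$. The maximal minors of $(p_iU)_{0\le i<k}$ are constant multiples, not all zero, of the Wronskian of a basis containing $f$. They therefore vanish at 1 to order at least $\operatorname{ord}_1f-k$. By Cauchy–Binet, $(p_i)_{0\le i<k}$ has a nonzero maximal minor $W$ with $\operatorname{ord}_1W\gg n$.

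After multiplication by a bounded power of $z$, $W$ is a polynomial of degree $O(n)$. It is homogeneous of degree $k$ in the coefficients of $P$, and is formed by a bounded number of differentiations and ring operations. The coefficients of $\Omega(\rho z)$ have height $O(w)$. Hence
$$h^*(W)=O(h^*(P)+n+w)=o(\ell).$$
But (2) gives $h^*(W)\ge w\operatorname{ord}_1W\gg\ell$. This is a contradiction. ∎

## 4. Auxiliary polynomials

Fix $r\ge2$ and a number field $K$ of degree $d$. For each $v\in S$, fix an invertible $r\times r$ matrix $\Xi_v$, with entries in $\mathbf E_K$ if $v=\infty$ and in $K$ otherwise. Fix vectors $c_v\in[-1,1]^r$ with $c_{\infty,i}-c_{\infty,k}\le1$ for all $i,k$.

Apply Lemma 6 to $\Xi_\infty$, and let $k_0$ be the degree of $\theta$. Put
$$H=\ell_m^2,\qquad D_j=\lfloor H/\ell_j\rfloor.$$
Then $D_j\ell_j\sim H$ and $n_jD_j=o(H)$.

Let $\mathcal B$ be the tensor product of $m$ copies $\mathbb Z[z_j,T_j,\theta_j]$ of $B$. It is taken over $\mathbb Z[z]$ in the clustered case and over $\mathbb Z$ in the scattered case. It is free over $\mathbb Z[z,T]$, and it is a domain by Lemma 6(3).

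Adjoin vectors $X_1,\dots,X_m$ of $r$ variables each. A *monomial* is an expression $z^lT^\gamma\theta^kX^\beta$ with $l\in\mathbb N^{m'}$ and $0\le k_j<k_0$. Define
$$l\cdot w=\sum l_jw_j,\qquad \Delta(l)=\prod_j\prod_{p\le N_j}p^{\lfloor l_j/(\kappa(p-1))\rfloor},$$
where $j$ runs over the distinct $z$-variables. Chebyshev's bound gives
$$e^{l\cdot w-o(H)}\le\Delta(l)\le e^{l\cdot w}.$$

Call a polynomial *integral* if $\Delta(l)$ times the coefficient of each monomial is an algebraic integer. Integral polynomials form a ring, since $\Delta(l)\Delta(l')$ divides $\Delta(l+l')$. Let $\|P\|$ be the sum, over all monomials, of $e^{l\cdot w}$ times the largest modulus of a conjugate of the coefficient.

For a real $a>0$ and an integer $A\ge1$, let $\mathcal W$ be the $\mathbb Q$-span of the monomials with
$$l_j<aH/w_j,\qquad\gamma_{j,i}<AD_j,\qquad|\beta_j|=D_j.$$
Its dimension is $e^{o(H)}$.

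Let $G_i^{[n]}$ be the Taylor polynomial of degree $n$ of $G_i$ at 0, and put
$$\mathcal G_j=\sum_{i\ge1}b_i(z_j,T_j)\,G_i^{[n_j]}(z_j).$$
Let $\Phi_\infty$ be the substitution $X_j\mapsto\mathcal G_jX_j$. For $p\in S$, let $\Phi_p$ be the substitution $X_j\mapsto\Xi_pX_j$. To a monomial attach the numbers
$$\omega_\infty=\sum_j\frac{c_\infty\cdot\beta_j}{D_j}-\frac{l\cdot w}{H},\qquad\omega_p=\sum_j\frac{c_p\cdot\beta_j}{D_j}.$$

A nonzero $P\in\mathcal W$ has **type** $(a,(\tau_v))$ if it is integral, $\|P\|\le e^{o(H)}$, and
$$\text{for each }v\in S,\text{ every monomial of }\Phi_vP\text{ has }\omega_v\le\tau_v.\tag{3}$$
The numbers $a,A,\tau_v$ are fixed along the sequence.

**Lemma 8.** *If the subspace of $\mathcal W$ defined by (3) has dimension $\gg\dim\mathcal W$, then it contains a polynomial of type $(a,(\tau_v))$.*

*Proof.* The coefficients of $z^l$ in $G_i$ have conjugates bounded by $C^{l+1}l!^{-1/\kappa}$. For $l\le n_j$,
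$$\rho_j^l\,l!^{-1/\kappa}=(\rho_j^\kappa/n_j)^{l/\kappa}(n_j^l/l!)^{1/\kappa}\le Q_j^{o(1)}.$$
So multiplication by an entry of $\mathcal G_j$, including reduction of powers of $\theta_j$, multiplies norms by at most $Q_j^{o(1)}$. Consequently
$$\|\Phi_vP\|\le e^{o(H)}\|P\|\qquad(P\in\mathcal W).\tag{4}$$

Also $z_j^{\kappa k}/k!$ is integral for $k\le n_j$. So $\mathcal G_j$ becomes integral after multiplication by a positive integer at most $C^{n_j}$. Hence a single positive integer of size $e^{o(H)}$ makes $\Phi_vP$ integral for all integral $P\in\mathcal W$.

Take as unknowns the coefficients of $P$ multiplied by $\Delta(l)$. After expansion in an integral basis of $K$, (3) is a linear system with integer coefficients of size $e^{o(H)}$. Apply Siegel's lemma to a maximal independent subsystem. ∎

Let $\bar c_v$ be the mean of the coordinates of $c_v$.

**Lemma 9.** *For a suitable $A$, polynomials of the following types exist far enough along the sequence.*

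*(I) If $\sum_v\bar c_v<0$: a type with $a+\sum_v\tau_v<0$, in the clustered case, for some $m$ depending only on the fixed data. If $K=\mathbb Q$ and $S=\{\infty\}$, one can take $m=1$.*

*(II) If $r=2$, $S=\{\infty\}$, $c_\infty=(0,-1)$ and $m=1$: the type $(a,-u)$, whenever $0<u\le1$ and $a>du^2/2$.*

*(III) If $r=2$, $S=\{\infty\}$ and $c_\infty=(c,c-1)$ with $0\le c<2/9$: a type with $ma+\tau_\infty<0$, in the scattered case, for some $m$ depending only on the fixed data.*

*Proof.* The map $\Phi_\infty$ raises each $\gamma_{j,i}$ by at most $C_0D_j$, for an integer $C_0$ depending only on the data in Lemma 6. For each $j$, this multiplies the number of possible $\gamma_j$ by $\chi=(1+C_0/A)^s$, which tends to 1 as $A\to\infty$. We check the hypothesis of Lemma 8 in each case.

(I) Choose $\eta>0$ with $\sum_v(\bar c_v+\eta)<0$. Take $a=1$ and $\tau_v=m(\bar c_v+\eta)$.

For uniformly random $\beta$, the sum $Z_v=\sum_jc_v\cdot\beta_j/D_j$ has independent terms in $[-1,1]$, each of mean $\bar c_v$. By Hoeffding's inequality, $Z_v>\tau_v$ has probability at most $e^{-m\eta^2/2}$. A monomial forbidden at $\infty$ has $Z_\infty>\tau_\infty$ and $l\cdot w\le2mH$.

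So the number of rational equations, divided by $\dim\mathcal W$, is at most
$$d\,(2m\chi^m+|S|)\,e^{-m\eta^2/2}+o(1).$$
Choose $m$ large, and then $A$ with $\chi^m\le2$. The ratio is then less than $1/2$, and $1+\sum\tau_v<0$.

If $K=\mathbb Q$ and $S=\{\infty\}$, take instead $m=a=1$ and $\tau_\infty=-1+\bar c_\infty/2$. A monomial is forbidden when $lw/H<Z_\infty-\tau_\infty$. The right side is positive and has mean $1+\bar c_\infty/2$. The ratio is thus at most $\chi(1+\bar c_\infty/2)+o(1)$, which stays below a constant less than 1 if $A$ is large.

(II) Put $\psi=lw/H+\beta_2/D$, where $\beta_2$ is the exponent of the second coordinate of $X$. Uniformly for $0\le u\le1$, the number of monomials with $\psi<u$ that can occur in $\Phi_\infty\mathcal W$ is at most
$$\Big(\frac{\chi u^2}{2a}+o(1)\Big)\dim\mathcal W.\tag{5}$$
Each gives $d$ rational equations. Choose $A$ with $d\chi u^2<2a$.

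(III) Take $a=2/9$ and $\eta>0$ with $c+2\eta<2/9$. Here $\mathcal W=\bigotimes_j\mathcal W_j$, and $\Phi_\infty$ acts factor by factor.

Order the monomials of each factor compatibly with $\psi$. Gaussian elimination gives a basis of $\mathcal W_j\otimes K$ whose nonzero images have distinct lowest monomials. For a random basis element, let $\psi_j$ be the value of $\psi$ on that monomial, with $\psi_j=\infty$ if the image is zero. The count (5) applies to each factor, so the mean of $\min(\psi_j,2/3)$ is at least
$$\int_0^{2/3}\Big(1-\frac94\chi u^2\Big)du-o(1)=\frac23-\frac29\chi-o(1).$$
This exceeds $4/9-\eta$ if $A$ is large.

By Hoeffding's inequality, for large $m$, all but a proportion $1/(2d)$ of the tensor products of basis elements satisfy $\sum\psi_j\ge m(4/9-2\eta)$. These satisfy (3) with $\tau_\infty=m(c-4/9+2\eta)$. The rational points of their span have codimension at most $\frac12\dim\mathcal W$. Finally, $ma+\tau_\infty=m(c-2/9+2\eta)<0$. ∎

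## 5. A nonzero algebraic number

The height of a hyperplane means the projective height of its equation.

**Proposition 10.** *Let $P$ have type $(a,(\tau_v))$. Let $V_j\subset\overline{\mathbb Q}^{\,r}$ be hyperplanes with $h(V_j)\gg\ell_j$, with bases $x_{j,1},\dots,x_{j,r-1}$. There is a number $\Gamma\ne0$ in the field generated by the coordinates of these vectors, with the following properties.*

*(a) There are numbers $\epsilon_v\ge0$, indexed by all places of $\mathbb Q$, with $\sum_v\epsilon_v\le(m'a+o(1))H$, such that every extension $|\cdot|$ of $|\cdot|_v$ satisfies*
$$\log|\Gamma|\le\epsilon_v+\sum_jD_j\max_k\log^+|x_{j,k}|.$$

*(b) If $v\in S$ and $|(\Xi_v^{-1}x_{j,k})_i|_v\le Q_j^{c_{v,i}+o(1)}$ for all $i,j,k$, then $\log|\Gamma|_v\le(\tau_v+o(1))H$.*

*Proof.* **Choice of $\Gamma$.** Let $\mathbf e_j$ be a standard basis vector outside $V_j$. Substitute in $P$
$$T_{j,i}=t_i(z_j)+u_{j,i},\qquad\theta_j=\theta(z_j,T_j),\qquad X_j=\sum_k\zeta_{j,k}x_{j,k}+u_{j,0}\mathbf e_j.\tag{6}$$
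Define $\nu(P)$ as in §3, giving the variables $\zeta_{j,k}$ weight 0. We claim that $\nu(P)=o(H)$.

Let $P^\flat\in\mathbb Q[z,T,X]$ be the determinant of multiplication by $P$ in the basis $(\theta^k)$. It is nonzero because $\mathcal B$ is a domain. It is a multiple of $P$ by Cayley–Hamilton, so $\nu(P)\le\nu(P^\flat)$.

Further, $P^\flat$ is homogeneous in each $X_j$, of degree $O(H/w_j)$ in $z_j$, and of degree $O(D_j)$ in $T_j,X_j$. It is integral, and $\|P^\flat\|\le e^{o(H)}$. So the coefficients of $P^\flat(\rho z,T,X)$ are algebraic integers whose conjugates are at most $e^{o(H)}$.

For each $j$, renumber the coordinates so that $V_j$ has the equation
$$X_{j,1}=y_jX_{j,2}+(\text{a combination of }X_{j,3},\dots,X_{j,r}),$$
with $h(y_j)\ge h(V_j)/(r-1)$. For each $k\ge3$ in turn, divide $P^\flat$ by the largest possible power of $X_{j,k}$ and set $X_{j,k}=0$. Then put $X_{j,2}=1$ and $X_{j,1}=Y_j$.

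These operations keep the polynomial nonzero, do not decrease $\nu$, and only discard coefficients. The result has $\deg^*=O(H)$ and $h^*=o(H)$. Proposition 7 proves the claim.

Let $\Gamma$ be a nonzero coefficient of a term of least weight in the expansion (6) of $P$.

**The infinite place.** Fix a small $\delta\in(0,1)$ such that the series in (6) converge for $|z-1|\le\delta$ and small $u$, and such that $b_0(z,t(z))\ne0$ on $|z-1|=\delta$. Apply Cauchy's inequality on the torus
$$|z_j-1|=\delta,\qquad|u_{j,i}|=Q_j^{-1},\qquad|\zeta_{j,k}|=1.$$
Since $\nu(P)=o(H)$, it gives $|\Gamma|\le e^{o(H)}\sup|P|$. The series $t,\theta$ and the polynomial $P$ have rational coefficients, so the same applies to every conjugate of $\Gamma$, using the conjugate vectors. This proves (a) at $\infty$, with $\epsilon_\infty=o(H)$.

For (b), note that $G_i-G_i^{[n_j]}=O(Q_j^{-1+o(1)})$ on the torus. So Lemma 6(4) gives
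$$\mathcal G_j=b_0(z_j,t(z_j))\,\Xi_\infty+O(Q_j^{-1+o(1)}).$$
Since $c_{\infty,i}\ge-1$ and $c_{\infty,k}-1\le c_{\infty,i}$, the vector $X_j'=\mathcal G_j^{-1}X_j$ satisfies $|X'_{j,i}|\le Q_j^{c_{\infty,i}+o(1)}$.

Now $P(X)=(\Phi_\infty P)(X')$. The factors $z^lT^\gamma\theta^k$ occurring here have total degree $o(H)$, so they are at most $e^{o(H)}$ on the torus. By (3) and (4), $\sup|P|\le e^{(\tau_\infty+o(1))H}$.

**The finite places.** In (6), replace $t_i(z_j)$ by its Taylor polynomial of degree $n_j$ at 1. This changes $u_{j,i}$ by terms of weight greater than $\ell_j$. It therefore leaves the terms of least weight, and $\Gamma$, unchanged.

For a prime $p$, use the Gauss norm with the following radii:

* for $z_j-1$, the radius $|q_0|_p^2\,p^{-1/(p-1)}$ if $p\le N_j$, and $|q_0|_p^2$ otherwise;
* for $u_{j,i}$ with $i\ge1$, the radius $|q_0|_p$;
* for $u_{j,0}$ and $\zeta_{j,k}$, the radius 1.

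By Lemma 6(2) and the truncation, $T_{j,i}$ has norm at most $|q_0|_p$, and $z_j$ and $\theta_j$ have norm at most 1.

Extracting the coefficient $\Gamma$ costs inverse powers of the radii. Their product over all $p$ is $e^{O(\nu(P))}=e^{o(H)}$. The coefficients of $P$ have the common denominator $\Delta(l)$ with all $l_j$ maximal, and this is at most $e^{m'aH}$. This proves (a).

For (b) with $p\in S$, change the radius of $u_{j,0}$ to $Q_j^{-1}$, which costs another factor $e^{o(H)}$. For this fixed $p$, the coefficients of $\Phi_pP$ have $p$-adic size at most $e^{o(H)}$. The identity $P(X)=(\Phi_pP)(\Xi_p^{-1}X)$ and (3) give the bound. ∎

Suppose all $x_{j,k}$ lie in $\mathbb Z_S^r$ and satisfy the hypothesis of (b) for every $v\in S$. Then the product formula for $\Gamma$ gives
$$m'a+\sum_{v\in S}\tau_v\ge0.\tag{7}$$

## 6. Proofs of Theorem 1, Corollary 2 and Theorem 3

For forms as in Theorem 1 and real numbers $c_{v,i}$, put
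$$\Pi_c(Q)=\{x\in\mathbb Z_S^r:\ |L_{v,i}(x)|_v\le Q^{c_{v,i}}\text{ for all }v,i\}.$$
In this section, *exceptional* means thin in case (a) of Theorem 1, and bounded in case (b).

**Proposition 11.** *Let $r\ge2$ and $\sum_{v,i}c_{v,i}<0$. There is a finite set of hyperplanes such that the $Q$ for which $\Pi_c(Q)$ contains a basis of a hyperplane outside this set form an exceptional set.*

*Proof.* Replacing $Q$ by a power, assume $|c_{v,i}|\le1/2$. Let $Q$ be large, and let $x_1,\dots,x_{r-1}\in\Pi_c(Q)$ span $V=y^\perp$, with $y\in\mathbb Z^r$ primitive. Write
$$y\cdot X=\sum_i\beta_{v,i}(y)L_{v,i}(X).$$
Let $I_v=\{i:\beta_{v,i}(y)\ne0\}$, and choose $i_v\in I_v$ with $c_{v,i_v}$ maximal. There are finitely many patterns $(I_v)$, and we treat each separately.

Suppose first that $\sum_vc_{v,i_v}<0$. Fix one integer vector $y_0$ with this pattern. For large $Q$, every $x\in\Pi_c(Q)$ has $\prod_{v\in S}|y_0\cdot x|_v<1$, hence $y_0\cdot x=0$. Thus $V=y_0^\perp$. These hyperplanes form the finite set.

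Suppose next that $\sum_vc_{v,i_v}\ge0$. We have $x_1\wedge\dots\wedge x_{r-1}=\lambda y$ with $\lambda\in\mathbb Z_S\setminus\{0\}$. Laplace expansion gives
$$|\lambda\beta_{v,i_v}(y)|_v\ll Q^{\sum_{i\ne i_v}c_{v,i}}.$$
Multiply over $v\in S$. Use (L) at $\infty$ and Liouville's inequality at the primes. We get $|y|^{-C}\ll Q^{\sum c_{v,i}}$, so $h(V)\gg\log Q$.

Suppose the set of $Q$ of this second kind is not exceptional. Let $\Xi_v$ be the inverse of the matrix of the $L_{v,i}$. Multiply $\Xi_\infty$ by a scalar, and choose $K$, so that §4 applies. In case (b) we can take $K=\mathbb Q$. Take $m$ from Lemma 9(I), with $m=1$ in case (b).

In case (a), for each $k\ge2$ some interval $[X,2X]$ contains $km$ values $\log\log Q$ at mutual distance at least $k$. Some $m$ of them lie in an interval of length $X/k$. Call the corresponding parameters $Q^{(1)}<\dots<Q^{(m)}$. In case (b), take any sequence $Q^{(1)}\to\infty$ from the set.

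Choose $n_j$ with $n_j\log n_j\sim\kappa\log Q^{(j)}$. This is a clustered sequence, and $\ell_j\sim\log Q^{(j)}$. Proposition 10 applies, and (7) contradicts Lemma 9(I). ∎

We also need Davenport's lemma, in the form due to Evertse (see [BG, §7.5]).

**Lemma 12.** *Let $M_1,\dots,M_r$ be independent linear forms on $\mathbb R^r$. Let $g_1,\dots,g_r$ be independent vectors with $|M_i(g_j)|\le\lambda_j$, where $\lambda_1\le\dots\le\lambda_r$. After permuting the forms, and adding to each $g_j$ an integer combination of its predecessors, we have $|M_i(g_j)|\ll_r\min(\lambda_i,\lambda_j)$.*

*Proof.* Permute the forms so that $M_r=\sum_{i<r}\beta_iM_i$ on the span of $g_1,\dots,g_{r-1}$, with $|\beta_i|\le1$. Apply induction to $M_1,\dots,M_{r-1}$ on this span. The relation then gives $M_r(g_j)\ll\lambda_j$ for $j<r$.

Some real combination of the new $g_1,\dots,g_{r-1}$ has the same values of $M_1,\dots,M_{r-1}$ as $g_r$. Round its coefficients to integers and subtract it from $g_r$. Now $M_i(g_r)\ll\lambda_i$ for $i<r$. The value of $M_r-\sum\beta_iM_i$ at $g_r$ has not changed, so $M_r(g_r)\ll\lambda_r$. ∎

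### Proof of Theorem 1

*Reduction to coefficients in $\mathbb Q_v$.* At $\infty$, split each form into its real and imaginary parts, which have coefficients in $\mathbf F$. At $p$, take a Galois number field $K$ containing the coefficients, and expand in a basis of $K$ over $K\cap\mathbb Q_p$. This basis is linearly independent over $\mathbb Q_p$.

In both cases, each component of $L_{v,i}$ is $O(|L_{v,i}(x)|_v)$ at rational $x$. By multilinearity of the determinant, we can select one component of each form and keep independence. So we may assume that the $L_{v,i}$ have coefficients in $\mathbb Q_v$, after decreasing $\varepsilon$.

*Reduction to one box.* Let $Q$ be large and let $x\neq0$ solve (1). The numbers $\log_Q|L_{v,i}(x)|_v$ are at most 2. Truncate them below at a large negative constant and round them up to a fine grid. Then $x\in\Pi_c(Q)$ for one of finitely many $c$ with negative sum. Fix $c$, with sum $-\delta$.

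*Successive minima.* The conditions at the primes define a lattice of covolume $\asymp Q^{-\sum_{p,i}c_{p,i}}$. The conditions at $\infty$ define a box. Let $\lambda_1\le\dots\le\lambda_r$ be the successive minima, attained at $g_1,\dots,g_r$.

Minkowski's theorem gives $\prod\lambda_i\asymp Q^\delta$. The product formula gives $\lambda_1\ge Q^{-C}$, so all $\log_Q\lambda_i$ are bounded. Since $\lambda_1\le1$ and $\lambda_r\gg Q^{\delta/r}$, there is a $k$ with $1\le k<r$ such that
$$\lambda_{k+1}>1,\qquad\lambda_k/\lambda_{k+1}\ll Q^{-\delta/r^2}.$$
Then $\Pi_c(Q)$ lies in $W=\operatorname{span}(g_1,\dots,g_k)$. It remains to show that $W$ belongs to a finite set when $Q$ is outside an exceptional set.

*Exterior powers.* Apply Lemma 12 to $M_i=Q^{-c_{\infty,i}}L_{\infty,i}$. For index sets $I,J$ of size $r-k$, form the exterior products $L_{v,I}$ and $g_J$. Put $c_{v,I}=\sum_{i\in I}c_{v,i}$ and $\lambda_I=\prod_{i\in I}\lambda_i$. Let $J_0=\{k+1,\dots,r\}$. For $J\ne J_0$ we have $|L_{p,I}(g_J)|_p\le Q^{c_{p,I}}$ and
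$$|L_{\infty,I}(g_J)|\ll Q^{c_{\infty,I}}\lambda_I\cdot\begin{cases}1&I\ne J_0,\\ \lambda_k/\lambda_{k+1}&I=J_0.\end{cases}$$
The product of these bounds over all $v$ and $I$ is $O(Q^{-\delta/r^2})$. Rounding exponents up gives one of finitely many systems with negative sum.

By Proposition 11, outside an exceptional set of $Q$, the hyperplane spanned by the $g_J$ with $J\ne J_0$ belongs to a finite set. This hyperplane is the annihilator of $g_1\wedge\dots\wedge g_k$, so it determines $W$. ∎

### Proof of Corollary 2

Put $L=\sum\xi_iX_i$. We show by induction on dimension that each rational subspace $W$ contains only finitely many counterexamples.

Consider the nonzero counterexamples in $W$ with $|x_{i_0}|=|x|$. Complete $X_{i_0}$ to a basis of $W^*$ consisting of coordinates, and replace $X_{i_0}$ by $L$. The forms remain independent, because $L$ vanishes on no rational line. Their product at $x$ has modulus at most $|x|^{-\varepsilon}$.

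Apply Theorem 1(b) in a basis of $W\cap\mathbb Z^r$. All but finitely many of these $x$ lie in finitely many proper subspaces of $W$, and induction applies. ∎

### Proof of Theorem 3

Write $\xi=\xi_1/\xi_0$ with $\xi_0,\xi_1\in\mathbf E_K$. Take $S=\{\infty\}$ and
$$\Xi_\infty=\begin{pmatrix}\xi_0&0\\ \xi_1&1\end{pmatrix},\qquad\text{so that}\qquad\Xi_\infty^{-1}\binom qp=\binom{q/\xi_0}{p-\xi q}.$$

(a) Suppose $\mu>9/2$ and $|\xi-p/q|\le q^{-\mu}$ for infinitely many reduced fractions. Take $m$ from Lemma 9(III) with $c=1/\mu$. Choose $m$-tuples of these fractions that grow fast enough to give a scattered sequence with $\ell_j\sim\mu\log q_j$. Apply Proposition 10 with $x_{j,1}=(q_j,p_j)$. Then (7) contradicts Lemma 9(III).

For the count, apply Theorem 1(a) to the forms $X_1$ and $\xi X_1-X_2$. It shows that the denominators of the solutions of $|\xi-p/q|<q^{-2-\varepsilon}$, apart from finitely many, form a thin set. Two distinct solutions with $q\le q'$ satisfy $q'\ge q^{1+\varepsilon}/2$. So each unit interval of values of $\log\log q$ contains $O(1)$ solutions, and the count follows.

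(b) We have $H(y)\asymp e^{kh(y)}$. So suppose that $\mu>2dk^2$ and that $|\xi-y|\le e^{-\mu h(y)}$ for infinitely many $y$ of degree $k$.

Take $m=1$, $\ell\sim\mu h(y)$ and $x_{1,1}=(1,y)$. Use Lemma 9(II) with $u=1/(dk)$ and any $a>1/(2dk^2)$. Apply the product formula to $\Gamma\in\mathbb Q(y)$, using Proposition 10(b) at the given complex embedding and Proposition 10(a) elsewhere. Dividing by $kH$ and passing to the limit gives
$$0\le a+\frac1\mu-\frac1{dk^2}.$$
This is false when $a$ is close to $1/(2dk^2)$.

Thus Koksma's exponents satisfy $w_k^*(\xi)\le2dk-1$. The classifications of Koksma and Mahler agree [Bu, Chapter 3], so a transcendental $\xi$ is an S-number. ∎

## 7. Proof of Theorem 4

Suppose $p(n)\le Cn$. Two blocks of length $n$ at positions $0\le i<j\le Cn$ coincide. So for some integer $P$,
$$|(b^j-b^i)\xi-P|\le b^{-n}.\tag{8}$$
Let $S$ consist of $\infty$ and the primes dividing $b$. Use the forms $X_1,X_2,\xi X_1-\xi X_2-X_3$ at $\infty$, and the coordinates at the primes. At $x=(b^j,b^i,P)$ the product in (1) is at most $b^{-n}$.

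Apply Theorem 1(a) with $Q=b^{C'n}$. Outside a thin set of $b^n$, the vector $x$ lies in one of finitely many rational planes. There are two kinds.

* **A plane $P=\alpha b^j+\beta b^i$.** Then (8) gives $|b^{j-i}(\xi-\alpha)-(\xi+\beta)|\le b^{-n}$. The left side is never zero, since $\xi$ is irrational, and it tends to infinity with $j-i$. So $n$ is bounded.
* **A plane that fixes $j-i$.** Then (8) reads $|b^i\xi'-P|\le b^{-n}$ for a fixed irrational $\xi'\in\mathbf F$. Apply Theorem 1(a) in the same way to $(b^i,P)$. Outside a thin set, $P/b^i$ takes finitely many values. So $n$ is bounded.

This proves thinness. Automatic sequences satisfy $p(n)=O(n)$ [Co], which gives the last assertion. ∎

## 8. Proof of Theorem 5

### Theorem 1(a) over a number field

Let $K$ have degree $d$. For each $v\in S$ and each embedding $\sigma:K\to\overline{\mathbb Q}$, take independent forms $L_{v,\sigma,i}$ with coefficients as in Theorem 1. Consider $S$-integral $x\in K^r$ with
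$$\max_{v,\sigma}|\sigma x|_v\le Q,\qquad\prod_{v,\sigma,i}|L_{v,\sigma,i}(\sigma x)|_v\le Q^{-\varepsilon}.\tag{9}$$
*Outside a thin set of $Q$, these $x$ lie in finitely many proper $K$-subspaces.*

To see this, apply Theorem 1(a) to $K^r=\mathbb Q^{dr}$, with $Q^2$ and $\varepsilon/4$ in place of $Q$ and $\varepsilon$. It gives $N$ proper $\mathbb Q$-subspaces. Fix $Nd$ integers $\lambda$ of $K$, any $d$ of which are linearly independent over $\mathbb Q$. For large $Q$, all the vectors $\lambda x$ satisfy the weakened inequalities. Outside a thin set, $d$ of them lie in one of the $N$ subspaces. That subspace contains $Kx$, so $x$ lies in its largest $K$-subspace.

### Representation of Mahler values

We use standard facts (see [AF3]). A Mahler function $f$ is a coordinate of a vector $F$ of convergent series over a number field, meromorphic in the unit disc, with $F(z)=A(z)F(z^q)$ for a rational matrix $A$.

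Choose $\beta=\alpha^{q^n}$ in a disc about 0 on which $F$ converges and $A$ has no nonzero pole. Iterate the equation $n$ times and take Laurent expansions at $\alpha$. This expresses $f(\alpha)$ as a linear combination, with algebraic coefficients, of the coordinates of $G(\beta)$, where $G$ consists of $F$ and finitely many of its derivatives. The vector $G$ satisfies a system of the same kind with no new poles.

Iterating again, for every $i$ the number $f(\alpha)$ is a linear combination of the coordinates of $G(\beta^{q^i})$. The coefficients lie in a fixed number field and have height $O(q^i)$. We take $i=\lfloor k/\log q\rfloor$, so that $q^i\asymp e^k$.

Now let $\eta_1,\dots,\eta_n\in\mathbf M$. Take sums and products of these representations and clear denominators. We obtain a number field $K$ of degree $d$, a set $S$, constants $C,c>0$, and fixed convergent series $g_{a,i}$ over $K$ in several variables, such that for all large $k$
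$$d_k\eta_a=\sum_{i=1}^Ny_{k,i}\,g_{a,i}(\mathbf z_k).\tag{10}$$
Here:

* $d_k$ is a positive integer;
* the $y_{k,i}$ are integers of $K$ whose conjugates have modulus at most $\exp(Ce^k)$;
* the coordinates of $\mathbf z_k$ are $S$-units of $K$, of height $O(e^k)$, with moduli between $\exp(-Ce^k)$ and $\exp(-ce^k)$.

Suppose $\sum_a\xi_a\eta_a=0$, where the $\xi_a\in\mathbf F$ are linearly independent over $\overline{\mathbb Q}$. We must show that every $\eta_a$ is zero.

### Passage to a module

Call a set of positive integers $k$ *negligible* if the numbers $\exp(e^k)$ form a thin set. Negligible sets form a proper ideal containing the finite sets. Choose an ultrafilter containing no negligible set, and use it to define "almost all $k$".

Let ${}^*K\subset{}^*\mathbb C$ be the fields of sequences modulo equality for almost all $k$. The fields ${}^*K$ and $\mathbb C$ are linearly disjoint over $K$, as one checks term by term. Inside ${}^*\mathbb C$ put
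$$\mathbf z=(\mathbf z_k),\qquad y_i=(y_{k,i}),\qquad R=\mathbb C[\mathbf z],\qquad M=\sum_iRy_i.$$
Then $R$ is a finitely generated domain, of some dimension $\delta$, and $M$ is torsion-free. Since $\mathbf z_k\to0$, the coordinates of $\mathbf z$ generate a maximal ideal $\mathfrak m$. In the $\mathfrak m$-adic completion $\widehat M$, put
$$\gamma_a=\sum_ig_{a,i}(\mathbf z)y_i,\qquad\gamma=\sum_a\xi_a\gamma_a.$$

It suffices to prove that $\gamma=0$. Indeed, each quotient $M/\mathfrak m^TM$ is obtained by extension of scalars from the analogous quotient over $K$, and the $\gamma_a$ are defined over $K$. So $\gamma=0$ forces $\gamma_a=0$ for all $a$. The truncation of $\gamma_a$ below degree $T$ then lies in $\mathfrak m^TM$. By (10),
$$|\eta_a|\ll_T\exp((C-cT)e^k)$$
for almost all $k$. Taking $T>C/c$ gives $\eta_a=0$.

### Proof that $\gamma=0$

Suppose $\gamma\ne0$. The module $M$ embeds in a free $R$-module of finite rank, so $\widehat M$ embeds in a free $\widehat R$-module. The completed local ring $\widehat R$ of a variety is reduced and equidimensional. Hence $\widehat R\gamma$ has dimension $\delta$.

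By the Artin–Rees lemma and the Hilbert–Samuel theorem, there is a $c'>0$ such that for large $t$,
$$\text{the elements }\mathbf z^\mu\gamma\ (|\mu|<t)\text{ have rank at least }c't^\delta\text{ in }M/\mathfrak m^tM.\tag{11}$$

Fix an integer $b\ge2$ with $cb\ge C+2$, and put $T=bt$. Let $V$ be the complex span of the monomials $\mathbf z^\mu y_i$ with $|\mu|<T$. Then $\dim V=O(t^\delta)$.

Choose a basis of $V$ among these monomials as follows. First take a basis of the span of those with $|\mu|\ge t$. Then complete it by monomials with $|\mu|<t$, which we call *low*. Let $x_k$ be the vector of values of the basis at $k$. It is $S$-integral. Since the coordinates of $\mathbf z_k$ are $S$-units, the product in (9) for the coordinate forms is at most $\exp(O(t^\delta)e^k)$.

For $|\mu|<t$, truncate $\mathbf z^\mu\sum_{a,i}\xi_ag_{a,i}(\mathbf z)y_i$ below degree $T$, and express the result in the basis. This gives a linear form $\Lambda_\mu$. Its coefficients lie in $\mathbf F$, because each monomial is a $K$-linear combination of the basis. By (10) and $\sum\xi_a\eta_a=0$,
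$$|\Lambda_\mu(x_k)|\ll_T\exp((C-cT)e^k)$$
for almost all $k$.

A combination of the $\Lambda_\mu$ that involves no low coordinate represents an element of $\mathfrak m^tM$. By (11), the matrix of low coefficients of the $\Lambda_\mu$ therefore has a nonzero minor of size at least $c't^\delta$. For $v=\infty$ and $\sigma$ the identity, replace the coordinates in this minor by the corresponding forms $\Lambda_\mu$. The forms remain independent.

For almost all $k$, each low coordinate of $x_k$ is nonzero, and so has modulus at least $\exp(-C(t+d)e^k)$. If $t\ge C(d+1)$, each replacement thus multiplies the product by $O_T(\exp(-te^k))$. The new product is
$$\ll_T\exp\big((O(t^\delta)-c't^{\delta+1})e^k\big).$$
Fix $t$ so large that this is at most $\exp(-e^k)$ for almost all $k$.

Then (9) holds with $Q=\exp(C'e^k)$ and $\varepsilon=1/C'$, for a suitable constant $C'$. The $k$ for which $Q$ lies in a given thin set are negligible. So almost all $x_k$ lie in a single proper subspace. This contradicts the linear independence of the basis of $V$. Hence $\gamma=0$, and Theorem 5 follows. ∎
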